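\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,indentfirst}

\newcommand{\rd}{\,\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\eps{\epsilon}
\def\supp{\textnormal{supp\,}}
\def\dist{\textnormal{dist\,}}
\def\tr{\textnormal{tr\,}}

\begin{document}

\title{Interaction energy minimizers with infinitely many components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the shape of the energy minimizers for the potentials $W(x)=\frac{|x|^a}{a}-\frac{|x|^b}{b}$ in two regimes outside the classical convexity range. In every dimension $d\ge3$ there is an open set of exponents for which the unique minimizer is supported on a solid ball together with infinitely many concentric spheres accumulating at its boundary. This rests on a classification of the supports of radial minimizers for all $4-d<b<6-d$, $b<a<2$. For $d=5,8,14,26$ there is an open set of exponents for which the minimizer is unique up to isometry but not radial: its symmetry group is that of Cartan's isoparametric cubic, which is $F_4$ when $d=26$. For $d=5$ this minimizer also has infinitely many components, and parts of different dimensions.
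\end{abstract}

\section{Introduction}

This paper concerns the global minimizers, among probability measures on $\R^d$, of
\begin{equation}
E[\rho]=\frac12\iint W(x-y)\rd\rho(y)\rd\rho(x),\qquad W(x)=\frac{|x|^a}{a}-\frac{|x|^b}{b},\qquad -d<b<a\,,
\end{equation}
with $|x|^0/0$ read as $\ln|x|$. A basic question is which shapes these minimizers can have. The available answers can be grouped as follows:
\begin{itemize}
\item For $2\le a\le4$ and $b<2$, the energy is strictly convex under linear interpolation of centered measures, so the minimizer is unique up to translation and radial \cite{Lop,CS}. The explicit examples are densities on balls \cite{CV,CH,CS,Shu1} and uniform measures on spheres \cite{DLM1,FM}. Uniqueness persists slightly beyond this range of $a$ \cite{Shu2}.
\item For $b>2$ the support is finite \cite{CFP}, and for a large set of exponents it is a regular simplex \cite{DLM2}.
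\item For $2-d<b<2$ the support has Hausdorff dimension at least $2-b$ \cite{BCLR}. Linear stability analysis predicts that the sphere loses its symmetry as $a$ grows \cite{BUKB}, and simulations show supports made of a few curves, surfaces or solid pieces \cite{BCLR,BUKB}.
\item Specially designed potentials have non-radial minimizers \cite{Shu3}, or minimizers with structure at all small scales \cite{CS}. In \cite{CS} it is asked whether fractal-like behavior can also occur for power laws when $d\ge2$.
\end{itemize}

We show that pure power laws do produce structure at arbitrarily small scales, on open sets of exponents and already in $\R^3$. The results are the following:
\begin{itemize}
\item Let $d\ge3$, $4-d<b<6-d$ and $b<a<2$. The support of a radial minimizer is either a finite union of spheres, or a closed ball (possibly a point) together with infinitely many spheres converging to its boundary (Theorem \ref{thm_class}). In particular it is never a ball or an annulus.
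\item For every $d\ge3$ there is an open set of exponents near $(2,4-d)$ for which the minimizer is unique up to translation and
\begin{equation}\label{cascade}
\supp\rho=\overline{B(0;r_*)}\cup\bigcup_{i=1}^\infty\partial B(0;r_i),\qquad r_1>r_2>\cdots,\quad r_i\to r_*>0
\end{equation}
(Theorem \ref{thm_rad}). For $d=3$ one can take $a=2-\eps$, $b=1+\eps/2$ with $\eps>0$ small.
\item For $d=5,8,14,26$ there is an open set of exponents near $(4,2)$ for which the minimizer is unique up to isometry, with symmetry group $SO(3)$, $PSU(3)\rtimes\mathbb Z_2$, $PSp(3)$, $F_4$ respectively (Theorem \ref{thm_sym}). For $d=5$ its support contains a four-dimensional band and infinitely many three-dimensional components converging to the edge of the band (Theorem \ref{thm_5}).
\end{itemize}
To our knowledge, these are the first power-law minimizers shown to have infinitely many components or parts of different dimensions.

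As in \cite{Shu1}, we apply successive Laplacians to the Euler-Lagrange condition. For our exponents this gives no local equation, but the sixth derivative of the potential has a sign between the components of the support. Section \ref{sec_qual} draws the consequences of this sign. The mechanism is the one behind chattering at third order state constraints in optimal control, found by Robbins \cite{Rob}. Section \ref{sec_rad} treats the radial minimizers. Section \ref{sec_sphere} relates the exponents near $(4,2)$ to an energy on the sphere. There the selection of Cartan's cubics comes from an extremal property recorded by Tkachev \cite{Tka}. Sections \ref{sec_sym} and \ref{sec_5} treat the non-radial minimizers.

All the pieces we find have integer dimension, so we do not decide whether a non-integer dimension is possible. Theorem \ref{thm_class} assumes radial symmetry, which we prove only for $(a,b)$ near $(2,4-d)$. We also do not count the components of the non-radial minimizers for $d=8,14,26$.

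\section{Qualitative results}\label{sec_qual}

For $a>0$, minimizers exist and are compactly supported \cite{CCP}. By \cite{BCLR} they satisfy
\begin{equation}\label{EL}
U:=W*\rho-2E[\rho]\ge0\quad\text{a.e.},\qquad U=0\quad\rho\text{-a.e.}
\end{equation}
Wherever $U$ is continuous, it is therefore nonnegative and vanishes on $\supp\rho$. We write $\sigma_R$ for the uniform probability measure on $\partial B(0;R)$, and $\sigma=\sigma_1$.

Fix $m\ge0$ and let $D=\frac{\rd^2}{\rd r^2}+\frac mr\frac{\rd}{\rd r}$. For a function $u$ on an open interval $I\subset(0,\infty)$ put
\[
u_1=r^mu',\qquad u_2=Du,\qquad u_3=r^m(Du)',\qquad \Phi=u_2u_3\,.
\]
We call $(u,Z)$ \emph{admissible} if $Z$ is closed in $I$, $u\ge0$, $u=0$ on $Z$, $u'''$ is locally absolutely continuous, and $u$ is smooth off $Z$ with $u^{(4)}=o(\dist(\cdot,Z)^{-1})$ and $u^{(5)}=o(\dist(\cdot,Z)^{-2})$ near $Z$. A \emph{gap} is a component of $I\setminus Z$ with both endpoints in $Z$.

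On $Z$ we have $u_1=0\le u_2$, and $u_2=0$ forces $u_3=0$. Thus $u_3$ and $\Phi$ have the same sign on $Z$. By Rolle's theorem, $u_2=u_3=0$ at accumulation points of $Z$.

\begin{lemma}\label{lem_1d}
(i) If $(u,Z)$ is admissible and $D^3u>0$ off $Z$, then $\Phi$ is nondecreasing on $Z$ and increases strictly across each gap. In particular there is no gap between two accumulation points of $Z$.

(ii) Let $\bar I\subset(0,\infty)$ be compact, and let $(u^j,Z_j)$ be admissible with $D^3u^j\ge c>0$ off $Z_j$. If $u^j\to0$ in $C^2(I)$ and $Z_j\to\bar I$ in Hausdorff distance, then $Z_j$ contains a nondegenerate interval for large $j$.
\end{lemma}

\begin{proof}
Three integrations by parts over a gap $(r',r'')$ give
\[
\Phi(r'')-\Phi(r')=\int_{r'}^{r''}\big(uD^3u+((Du)')^2\big)r^m\rd r>0\,.
\]
Since $\Phi$ is absolutely continuous and $\Phi'=0$ a.e. on $Z$, this proves (i).

For (ii), take a gap of length $L$. Let $\psi$ solve $D^3\psi=0$ with a double zero at $r'$ and a triple zero at $r''$. If $m=0$, then $\psi=(r-r')^2(r''-r)^3$ and
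\[
6L^2u''(r'')=18L^2u''(r')+2L^3u'''(r')+\int_{r'}^{r''}\psi u^{(6)}\rd r\,.
\]
For general $m$, rescaling the gap to unit length shows that the same identity holds for $u_2$, $r^{-m}u_3$, $D^3u$, with coefficients changed by factors $1+O(L)$. So for short gaps
\begin{equation}\label{double}
u_3(r')\ge0\quad\Longrightarrow\quad u_2(r'')\ge2u_2(r')+c'L^4\,.
\end{equation}
The mirror statement holds if $u_3(r'')\le0$.

Suppose $Z_j$ contains no interval. By (i) it has at most one accumulation point, so its gaps have total length $|I|-o(1)$. By (i) again, all gaps but at most one belong to two chains of consecutive gaps, to which \eqref{double} and its mirror apply. The $i$-th gap from the outer end of a chain has length at most $C(2^{-i}\|u^j\|_{C^2})^{1/4}$. Hence the total length tends to $0$, a contradiction.
\end{proof}

\section{The cases $a<2$ and $b>4-d$}\label{sec_rad}

\subsection{The possible supports}

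\begin{theorem}\label{thm_class}
Let $d\ge3$, $4-d<b<6-d$ and $b<a<2$. Let $\rho$ be a compactly supported radial probability measure of finite energy satisfying \eqref{EL}. Then $\supp\rho$ is either a finite union of spheres, or
\[
\supp\rho=\overline{B(0;r_*)}\cup\bigcup_{i=1}^\infty\partial B(0;r_i),\qquad r_1>r_2>\cdots,\quad r_i\to r_*\ge0\,.
\]
If $r_*>0$, the convergence is at least geometric.
\end{theorem}

\begin{proof}
Write $U(x)=u(|x|)$ and $Z=\{r>0:\partial B(0;r)\subset\supp\rho\}$. Since $b+d-1>3$, differentiating the spherical averages of $W$ shows that $(u,Z)$ is admissible on $(0,\infty)$, with $m=d-1$. The origin is not an isolated point of $\supp\rho$: an atom there would give infinite energy if $b\le0$, and $U<0$ nearby if $b>0$. If $0\notin\supp\rho$, we call $[0,\min Z)$ the central gap.

Let $M_p=|\cdot|^p*\rho$ and $F=\Delta^2W*\rho$. Then $\Delta^2U=F\in L^1_{\rm loc}(\R^d)$, and
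\begin{equation}\label{F}
F=c_bM_{b-4}-c_aM_{a-4},\qquad \Delta^3W*\rho=e_bc_bM_{b-6}-e_ac_aM_{a-6}\,,
\end{equation}
where $c_p=(2-p)(p+d-2)(p+d-4)$ and $e_p=(4-p)(6-d-p)$. Here $c_a,c_b>0$ and $e_b>\max\{e_a,0\}$. Both kernels are bounded below and tend to $+\infty$ at the origin, so both functions in \eqref{F} are lower semicontinuous.

Since $p\mapsto M_p(x)$ is log-convex, $M_{a-6}/M_{a-4}\le M_{b-6}/M_{b-4}$. If $F(x)\ge0$, this gives $c_aM_{a-6}\le c_bM_{b-6}$ at $x$. Therefore
\begin{equation}\label{key}
F(x)\ge0\quad\Longrightarrow\quad(\Delta^3W*\rho)(x)>0\,.
\end{equation}
Thus, outside $\supp\rho$, $F$ has no nonnegative local maximum and $U$ vanishes on no open set.

\emph{Step 1: if $(r',r'')$ is a gap with $u_3(r')\ge0$, or the central gap, then $u_3(r'')>0$.} In a gap, $u_1$ vanishes at both ends and takes the signs $+,-$ in this order. So $u_2$ takes the signs $+,-,+$, and $u_3$ takes the signs $-,+$. If $u_3(r')\ge0\ge u_3(r'')$, then $F$ takes the signs $-,+,-$, against \eqref{key}. In the central gap, $u_1$ vanishes at both ends and is somewhere negative, so $u_3$ is somewhere positive. Since $u_3(0)=0$, the inequality $u_3(r'')\le0$ would make $F$ take the signs $+,-$. This again gives a positive local maximum.

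\emph{Step 2: near an accumulation point $\bar r\ge0$ of $Z$, we have $D^3u\ge c>0$ off $Z$.} By lower semicontinuity it suffices to show $(\Delta^3W*\rho)(x)>0$ for $|x|=\bar r$. This is clear if $M_{b-6}(x)=\infty$. Otherwise the mean of $U$ over $\partial B(x;t)$ equals
\[
U(x)+\frac{t^2}{2d}(\Delta W*\rho)(x)+\frac{t^4}{8d(d+2)}F(x)+o(t^4)\,.
\]
This follows by dominated convergence, as the corresponding remainder for $W$ at $z$ is at most $Ct^4|z|^{b-4}$. The first two terms vanish because the zeros of $u$ accumulate at $\bar r$. Hence $F(x)\ge0$, and \eqref{key} applies.

So Lemma \ref{lem_1d}(i) holds near $\bar r$. Moreover $\Phi\to0$ as $r\to\bar r$ in $Z$. For $\bar r=0$ this is because $u_3(r)=|S^{d-1}|^{-1}\int_{B(0;r)}F$, and $0\le u_2\le\sup\Delta W<\infty$ on $Z$.

\emph{Step 3: $u_3\ge0$ on $Z$.} Otherwise let $\bar r=\inf\{r\in Z:u_3(r)<0\}$. If the infimum is attained, $\bar r$ is isolated in $Z$, and Step 1 is contradicted on the gap ending at $\bar r$. If not, $\bar r$ is an accumulation point, and $\Phi\ge0$ on $Z$ just to its right by Step 2. This is again a contradiction.

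Consequently $\Phi>0$ at the right end of every gap. If $\bar r>0$ is an accumulation point, then $\Phi\le0$ on $Z$ at and just to the left of $\bar r$. So $Z$ contains a left neighborhood of $\bar r$. It follows that the set of accumulation points is empty or an interval $[0,r_*]$.

\emph{Step 4: if $r_*>0$, then $Z$ accumulates at $r_*$ from the right.} Suppose that $(r_*,r'')$ is a component of the complement of $Z$, with $r''\le\infty$. Since $F=0$ a.e. in $B(0;r_*)$, lower semicontinuity gives $F(r_*)\le0$. Moving $x$ radially outward increases its distance to every point of $\overline{B(0;r_*)}$, so dominated convergence gives $F(r_*+)=F(r_*)\le0$.

We have $u=u_1=u_2=u_3=0$ at $r_*$. If $r''<\infty$, then $u_2$, $u_3$ and $F$ all take the signs $+,-,+$. If $r''=\infty$, then $F$ is somewhere positive and tends to $0$ at infinity. In both cases $F$ has a positive local maximum, against \eqref{key}.

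The geometric rate follows from \eqref{double} and Steps 2 and 3.
\end{proof}

\subsection{The exponents near $(2,4-d)$}

\begin{theorem}\label{thm_rad}
Let $d\ge3$. Let $J$ be a compact subset of $(\frac13,\frac47)$ if $d=3$, and of $(0,\frac2{d+4})$ if $d\ge4$. If $\eps>0$ is small enough and
\[
a=2-\eps,\qquad b=4-d+\kappa\eps,\qquad\kappa\in J\,,
\]
then the minimizer of $E$ is unique up to translation and radial, and its support has the form \eqref{cascade}.
\end{theorem}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence with $\eps\to0$ and $\kappa$ convergent. We omit the index.

\emph{Step 1: uniqueness.} This is the extended convexity argument of \cite{Shu2}. Add a constant so that $\min W=0$. Then the minimal energies are bounded, and $W\ge c|x|^{3/2}-C$. By \eqref{EL}, more than half of the mass lies within a fixed distance of any point of the support. So centered minimizers lie in a fixed ball.

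Let $\eta$ be the difference of two of them. Then
\[
\iint W\rd\eta\rd\eta\ge c\int|\xi|^{-d-b}|\hat\eta|^2\rd\xi-C\eps\int|\xi|^{-d-a}|\hat\eta|^2\rd\xi\,.
\]
Since $\eta$ has zero mass and first moment, $|\hat\eta(\xi)|\le C|\xi|^2\|\eta\|_{H^{-(d+b)/2}}$ for $|\xi|\le1$. So the second integral is bounded by a constant times the first, and the right side is positive unless $\eta=0$. The left side is nonpositive by minimality. Hence the centered minimizer $\rho$ is unique, and therefore radial. By Theorem \ref{thm_class}, it remains to show that $Z$ contains an interval.

\emph{Step 2: the outer sphere.} By lower semicontinuity of the energy, $\rho$ converges to the minimizer for $(a,b)=(2,4-d)$. This is $\sigma_R$ with $R^{d-2}=2/d$ \cite{FM}. Its potential $U$ is positive for $|x|>R$, so $r_1:=\max Z\to R$. In $B(0;R)$, formula \eqref{F} gives $\eps^{-1}\Delta^2W*\sigma_R\to F_0$, where
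\[
F_0(Rx)=\frac{d(d-2)}{R^2}\Big(\frac{\kappa}{1-|x|^2}-(|\cdot|^{-2}*\sigma)(x)\Big)\,.
\]
We claim that
\begin{equation}\label{F0}
\Delta F_0>0,\qquad\int_{B(0;R)}F_0\,(R^2-|x|^2)^2\rd x<0\,.
\end{equation}
For $d=3$, $|\cdot|^{-2}*\sigma=\sum_{i\ge0}|x|^{2i}/(2i+1)\ge1$, and the two inequalities follow from $\kappa>\frac13$ and $\kappa<\frac47$ respectively. For $d\ge4$, $|\cdot|^{-2}*\sigma$ is superharmonic and at least $\frac12$, and the second inequality follows from $\kappa<\frac2{d+4}$. In particular $F_0$ is strictly increasing in $|x|$.

The kernels $\Delta^2W$ and $\Delta^3W$ are bounded below by $-C\eps$. Since $|\cdot|^{-d}*\sigma_R=\infty$ on $\partial B(0;R)$, Fatou's lemma gives a fixed $r_0<R$ with $F>0$ on $[r_0,r_1]$. On the other hand, $F$ vanishes a.e. on intervals in $Z$. It is also negative somewhere in every gap, by Steps 1 and 3 of the previous proof. Hence $Z\cap[r_0,\infty)=\{r_1\}$, and
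\[
\rho=(1-\eps|\nu|)\sigma_{r_1}+\eps\nu,\qquad\supp\nu\subset B(0;r_0),\qquad\eps|\nu|\to0\,,
\]
where $|\nu|$ is the mass of the positive measure $\nu$.

\emph{Step 3: the limit.} Let $v=u/\eps$ and fix $r_0<r_0'<R$. We have $v_3\ge-Cr^d$ on $(0,r_1)$. Since $c_b|x|^{b-4}\to c_0\delta_0$ locally, with $c_0>0$, we also have $v_3\ge c|\nu|-C$ on $(r_0',r_1)$. If $\nu\ne0$, there is a point of $Z$ below $r_0$, where $v_1=0\le v_2$. Integrating twice from that point and using $v_1(r_1)=0$, we get $|\nu|\le C$. So we may assume $\nu\to\nu_0$.

Now $|v_3|\le C(1+|\ln(r_1-r)|)$ and $v(r_1)=v_1(r_1)=v_1(0)=0$. Hence $v$ converges in $C^2$, away from the origin and up to the boundary, to a radial function $\bar v$ with
\[
\Delta^2\bar v=F_0+c_0\nu_0\ \text{ in }B(0;R),\qquad\bar v\ge0,\qquad\bar v(R)=\bar v'(R)=0\,.
\]
Moreover $\bar v=0$ on $\supp\nu_0\setminus\{0\}$.

The measure $\nu_0$ has no atom at $0$. Indeed, an atom would give $\bar v_2(t)\to-\infty$ as $t\to0$. Since $v_3\ge-Cr^d$, we would get $v_2<0$ on a fixed interval $(0,t)$, which therefore could not meet $Z$. Testing the equation with $(R^2-|x|^2)^2$ and using \eqref{F0} shows $\nu_0\neq0$. So $\supp\nu_0$ contains a sphere of some radius $\bar r>0$.

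We claim that $\bar v=0$ on $(0,\bar r)$. Otherwise let $(r',r'')\subset(0,\bar r)$ be a component of $\{\bar v>0\}$. As in Step 1 of the previous proof, $\bar v_3$ passes there from a nonpositive to a positive value. So $\bar v_3>0$ and $F_0>0$ at some $t\in(r',r'')$. As $F_0$ is increasing and $\nu_0\ge0$, we get $\bar v_3>0$ on $(t,R)$. With $\bar v_1(r'')=0\le\bar v_2(r'')$ this gives $\bar v'(R)>0$, a contradiction. Hence $c_0\nu_0=-F_0>0$ in $B(0;\bar r)$.

\emph{Step 4: the solid core.} On $I=(\bar r/3,2\bar r/3)$ we have $v\to0$ in $C^2$ and $Z\cap I\to\bar I$. Off $Z$, the outer sphere contributes $\Delta F_0+o(1)$ to $D^3v$, and $\nu$ contributes at least $-C\eps|\nu|$. So $D^3v\ge c>0$, and Lemma \ref{lem_1d}(ii) shows that $Z$ contains an interval.
\end{proof}

\section{Connection between the exponents near $(4,2)$ and an energy on the sphere}\label{sec_sphere}

From now on $d=3k+2$ with $k\in\{1,2,4,8\}$, and
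\begin{equation}\label{ab}
a=4+\tau\eps,\qquad b=2-\eps,\qquad \tau>\tau_*:=\frac{d+3}d\,,
\end{equation}
with $\tau$ close to $\tau_*$ and $\eps>0$ small. Write $W=W_0+\eps g$, where $W_0=\frac{|x|^4}4-\frac{|x|^2}2$ and
\[
g=g^{\rm r}+g^{\rm a},\qquad g^{\rm r}=\frac1\eps\Big(\frac{|x|^2}2-\frac{|x|^b}b\Big),\qquad g^{\rm a}=\frac1\eps\Big(\frac{|x|^a}a-\frac{|x|^4}4\Big)\,.
\]
Uniformly in $\eps$ and $|x|\le4$,
\begin{equation}\label{gb}
|\nabla^ig^{\rm r}|\le C_i|x|^{b-i}\quad(i\ge3),\qquad|\nabla^ig^{\rm a}|\le C_i|x|^{7/2-i}\quad(i\ge0)\,.
\end{equation}
As $\eps\to0$, $g$ converges in $C^1_{\rm loc}$ to $g_0=\frac12|x|^2\ln|x|+\frac\tau4|x|^4\ln|x|-\frac14|x|^2-\frac\tau{16}|x|^4$.

For centered $\rho$, let $\Sigma=\int x\otimes x\rd\rho$, with trace $m$ and traceless part $\Sigma^\circ$. Then
\[
\iint W_0\rd\rho\rd\rho=\frac12\int(|x|^2-m)^2\rd\rho+\frac{d+1}dm^2-m+|\Sigma^\circ|^2\,.
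\]
So, as in \cite{DLM2}, the minimizers for $W_0$ are the probability measures on the sphere of radius $R=\sqrt{d/(2d+2)}$ with no spherical harmonics of degrees $1$ and $2$. We identify this sphere with $S=S^{d-1}$. From now on a subscript $\ell$ denotes the component of degree $\ell$ relative to $\sigma$, and $\|\cdot\|$ is the norm of $L^2(\sigma)$.

On the unit sphere the kernel $|x-y|^p$ has the classical eigenvalues
\[
\frac{2^{p+d-2}\,\Gamma(\frac d2)\,\Gamma(\frac{p+d-1}2)}{\sqrt\pi}\,\frac{(-p/2)_\ell}{\Gamma(\ell+d-1+p/2)}\,.
\]
Differentiate at $p=2$ and $p=4$. For a minimizer $\nu$ of the $W_0$-energy we find that $\iint g_0\rd\nu\rd\nu$ equals a constant plus
\begin{equation}\label{J}
\cJ(\nu)=\sum_{\ell\ge3}\lambda_\ell\|\nu_\ell\|^2,\qquad\lambda_\ell=c_*\frac{(\ell-3)!}{(\ell+d)!}\big((\ell-2)(\ell+d)-\tau d\big)\,,
\end{equation}
where $c_*>0$ depends only on $d$. Thus $\delta:=-\lambda_3>0$ is small, and $\lambda_\ell\asymp\ell^{-2s}$ for $\ell\ge4$, with $s=\frac{d+1}2$. A \emph{minimizer of $\cJ$} will mean a minimizer among probability measures on $S$ with $\nu_1=\nu_2=0$.

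We recall the facts we need about Cartan's cubics \cite{Car,CR}. Identify $\R^d$ with the traceless Hermitian $3\times3$ matrices over $\mathbb F=\R,\mathbb C,\mathbb H,\mathbb O$, with $|x|^2=\tr x^2$, and let $P_*(x)=\sqrt6\,\tr x^3$. Up to $O(d)$, this is the only harmonic cubic with $|\nabla P|^2=9|x|^4$. Its stabilizer $\cG\subset O(d)$ is $SO(3)$, $PSU(3)\rtimes\mathbb Z_2$, $PSp(3)$ or $F_4$. The $\cG$-orbits in $S$ are the level sets of $P_*$, and the invariant harmonic cubics are the multiples of $P_*$. The minimum set $M=\{P_*=-1\}\subset S$ is the projective plane over $\mathbb F$, embedded by its first eigenspace. It has codimension $k+1$ in $S$, and $1+P_*\asymp\dist(\cdot,M)^2$.

Let $T$ be the tangent space at $P_*$ to its $O(d)$-orbit. We call a centered measure \emph{aligned} if $P_*$ is a nearest point of this orbit to the harmonic cubic representing the functional $P\mapsto\int P(x/R)\rd\rho$. That cubic is then orthogonal to $T$. Every centered measure can be aligned by an element of $O(d)$, and alignment is preserved by $\cG$ and by weak limits.

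\begin{lemma}\label{lem_cartan}
(i) Every minimizer of $\cJ$ satisfies $\|\nu_3\|\ge\|P_*\|$. As $\tau\downarrow\tau_*$, the aligned minimizers converge to $(1+P_*)\sigma$.

(ii) A harmonic cubic that vanishes on $M$ belongs to $T$.
\end{lemma}

\begin{proof}
Comparison with $(1+P_*)\sigma$ gives
\begin{equation}\label{cmp}
\sum_{\ell\ge4}\lambda_\ell\|\nu_\ell\|^2\le\delta\big(\|\nu_3\|^2-\|P_*\|^2\big)\,.
\end{equation}
So $\|\nu_3\|\ge\|P_*\|$, and any limit is $(1+P)\sigma$ with $P$ a harmonic cubic and $\|P\|\ge\|P_*\|$. Since $P$ is odd, $|P|\le1$ on $S$. Kellogg's inequality \cite{Kel} gives $|\nabla P|\le3$ on $S$. As in \cite{Tka}, it follows that
\[
3(d+4)\|P\|^2=\int|\nabla P|^2\rd\sigma\le9=3(d+4)\|P_*\|^2\,.
\]
Equality forces $|\nabla P|^2=9|x|^4$, which proves (i).

For (ii), note that $|x|^2=1$, $P_*=-1$ and $\nabla P_*=-3x$ on $M$. So every polynomial of degree at most three agrees on $M$ with a homogeneous cubic. These restrictions make up the first four eigenspaces of $M$, of total dimension $28,100,490,3003$. The homogeneous cubics have dimension $35,120,560,3276$, so those vanishing on $M$ have dimension $7,20,70,273$. This equals $\dim O(d)-\dim\cG=\dim T$. The elements of $T$ vanish on $M$, since $M$ consists of critical points of $P_*|_S$.
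\end{proof}

A \emph{limit pair} $(\nu,u)$ is a minimizer $\nu$ of $\cJ$ together with a continuous $u\ge0$ on $S$ such that $u=0$ on $\supp\nu$ and $u_\ell=\lambda_\ell\nu_\ell$ for $\ell\ge3$. We use polar coordinates $x=t\omega$, and write
\[
U=Q+\eps V,\qquad Q=\tfrac14(t^2-R^2)^2,\qquad V=p+g*\rho\,.
\]
For centered $\rho$, the function $p$ is a polynomial of degree at most two.

\begin{proposition}\label{prop_lim}
Let $\tau$ be close to $\tau_*$. Consider centered minimizers $\rho$ of $E$ along a sequence with $\eps\to0$ and parameters converging to $\tau$. Then, along a subsequence:

(i) $\rho$ converges to a minimizer $\nu$ of $\cJ$, and $p$ converges.

(ii) $V$ is bounded in $C^{1,1}$ and in $H^{(d+b)/2+1}$ on $B(0;2)$.

(iii) $\supp\rho$ lies on a graph $t=h(\omega)$, on which $\partial_tU=0$, with $|h-R|+|\nabla h|\le C\eps$. The functions $u^\eps(\omega)=\eps^{-1}U(h(\omega)\omega)$ converge uniformly to $u=\lim V|_{t=R}$, and $(\nu,u)$ is a limit pair.
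\end{proposition}

\begin{proof}
Exchanging mass between neighborhoods of $x,y\in\supp\rho$ gives $W(x-y)\le0$. Hence $\supp\rho\subset B(0;\frac32)$. Comparing energies with the minimizers for $W_0$ shows that any limit $\nu$ is such a minimizer and minimizes $\cJ$. Consequently $\eps p\to0$.

Suppose that the size $N$ of the coefficients of $\eps p$ satisfies $N/\eps\to\infty$, and let $\eps p/N\to\bar p\neq0$. On $\supp\rho$ we have $U=\partial_tU=0$. So there $t^2-R^2=O(N)$ and $Q=O(N^2)$, whence $\bar p=0$ on $\supp\nu$. By Lemma \ref{lem_cartan}(i), for $\tau$ close to $\tau_*$ this forces $\bar p=c(t^2-R^2)$ with $c\neq0$. Now $\partial_tU=0$ gives $m-R^2=-2cN+o(N)$. But direct computation gives $\Delta(\eps p)=(d+2)(m-R^2)$, while $\Delta(\eps p)=2dcN+o(N)$. This contradiction proves (i), and shows that $t=R+O(\eps)$ on $\supp\rho$.

Let $\Lambda(z)=(|z|^{-\eps}-1)/\eps$, which is bounded below for $|z|\le4$. We have
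\[
\nabla^2g^{\rm r}=-\Lambda I+(1+\eps\Lambda)\frac{z\otimes z}{|z|^2}\,.
\]
At $x\in\supp\rho$, the second differences of $U$ in a direction orthogonal to $x$ are nonnegative, and $Q$ contributes $O(\eps)$ to their quotients. Fatou's lemma gives $\Lambda*\rho\le C$ on $\supp\rho$. If $x'$ is a nearest point of the support to $x$, then $|x'-y|\le2|x-y|$ for $y\in\supp\rho$, so the bound extends to $B(0;2)$. This is the $C^{1,1}$ estimate.

Away from the origin, $\hat\Lambda\asymp|\xi|^{\eps-d}$. So $\iint\Lambda\rd\rho\rd\rho\le C$ bounds $\rho$ in $H^{1-(d+b)/2}$. By \eqref{gb}, convolution with $g$ gains $d+b$ derivatives locally. This proves (ii).

Finally, $\partial_t^2U\ge c>0$ near $t=R$ by (ii). So $\partial_tU=0$ defines $h$ with the stated bounds, and the rest of (iii) follows.
\end{proof}

\section{The symmetry group for $d=5,8,14,26$}\label{sec_sym}

The next lemma is the nondegeneracy that replaces convexity.

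\begin{lemma}\label{lem_rigid}
Let $\tau$ be close to $\tau_*$, let $(\nu,u)$ be an aligned limit pair, and let $\nu'$ be an aligned minimizer of $\cJ$. Suppose that $\eta\in H^{-s}(S)$ satisfies $\eta_\ell=0$ for $\ell\le2$, $\eta_3\perp T$, $\cJ(\eta)\le0$, and
\begin{equation}\label{test}
|\langle\eta,\phi u\rangle|\le\delta\,\|\phi\|_\infty\|\eta_3\|\,\|\nu_3-\nu_3'\|\qquad\text{for all smooth }\phi\,.
\end{equation}
Then $\eta=0$.
\end{lemma}

\begin{proof}
We argue by contradiction along a sequence $\tau\downarrow\tau_*$. Let $\beta=\|\nu_3-P_*\|\to0$, and define $r$ by $r^{2s+k+3}=\delta$. From $\int u\rd\nu=0$ we get $\int u\rd\sigma=-\cJ(\nu)\le\delta\|\nu_3\|^2$. Since $u\ge0$, the components of $u$ of degree at most three are $O(\delta)$. Using \eqref{cmp} and $u_3=-\delta\nu_3$, we obtain
\begin{equation}\label{ub}
\|u\|_{H^s}^2\le C\delta(\beta+\delta),\qquad\int u(1+P_*)\rd\sigma\le\delta\langle\nu_3,\nu_3-P_*\rangle\le C\delta\beta\,.
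\end{equation}

\emph{Step 1: $\beta\le Cr^2$.} We may assume $\beta>0$ and $(\nu_3-P_*)/\beta\to AP_*+P$, where $P$ is orthogonal to $P_*$ and $T$. Since $\|\nu_3\|\ge\|P_*\|$, we have $A\ge0$. The mean of $P$ over $M$ is zero by invariance. So $AP_*+P$ has nonpositive mean on $M$, and it does not vanish identically there by Lemma \ref{lem_cartan}(ii).

Hence $1+\nu_3\le-c\beta$ in a tube of radius $\varrho=c\sqrt\beta$ over a fixed open subset of $M$. Test $\nu\ge0$ with a bump function of height one in this tube. Its $H^s$ norm is $O(\varrho^{(k+1)/2-s})$, so \eqref{cmp} gives
\[
\beta\varrho^{k+1}\le C\varrho^{(k+1)/2-s}\sqrt{\delta\beta}\,.
\]
This means $\varrho\le Cr$.

\emph{Step 2: the limit of $u/\delta$.} Along a subsequence, $\delta^{-1}u\sigma$ converges to a positive measure $\mu$. It is nonzero because $\mu_3=-P_*$, and it is supported on $M$ by \eqref{ub}. Let $y\in\R^{k+1}$ be a normal coordinate to $M$. On each normal fiber, Poincar\'e's inequality modulo polynomials gives
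\[
\int_{|y|<\varrho}u\rd y\le C\varrho^{s+(k+1)/2}\|u\|_{H^s(\text{fiber})}+C\int_{\varrho<|y|<2\varrho}u\rd y\,.
\]
Take $\varrho=Lr$ with $L$ fixed, and integrate over an open set $O\subset M$. By \eqref{ub} and Step 1, $\|u\|_{H^s}\le C\sqrt\delta\,r$ and $\int_{|y|>Lr}u\rd\sigma\le C\delta L^{-2}$. Therefore
\[
\mu(O)\le CL^{s+(k+1)/2}|O|^{1/2}+CL^{-2}\,.
\]
Since $L$ is arbitrary, $\mu$ is absolutely continuous on $M$.

\emph{Step 3.} If $\eta\neq0$, then $\cJ(\eta)\le0$ lets us normalize $\|\eta_3\|=1$, and gives $\|\eta-\eta_3\|_{H^{-s}}\le C\sqrt\delta$. So \eqref{test} and \eqref{ub} give $\int\phi u\,\eta_3\rd\sigma=o(\delta)$. A limit of $\eta_3$ therefore vanishes $\mu$-a.e., hence on a subset of $M$ of positive measure, hence on $M$ by analyticity. It has norm one and is orthogonal to $T$. This contradicts Lemma \ref{lem_cartan}(ii).
\end{proof}

\begin{theorem}\label{thm_sym}
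Let $d\in\{5,8,14,26\}$. There is $\tau_d>\tau_*$ with the following property. For every compact $J\subset(\tau_*,\tau_d)$, all sufficiently small $\eps>0$ and all $\tau\in J$, the minimizer of $E$ with exponents \eqref{ab} is unique up to isometries of $\R^d$. Its symmetry group is conjugate to $\cG$.
\end{theorem}

\begin{proof}
It suffices to show that there is only one aligned minimizer. It is then $\cG$-invariant. Its component of degree three is a nonzero multiple of $P_*$, so it has no other symmetry.

Suppose that $\rho\ne\rho'$ are aligned minimizers along a sequence as in Proposition \ref{prop_lim}. Let $\eta=\rho-\rho'$ and $N^2=\iint g^{\rm r}\rd\eta\rd\eta$. Since $\eta$ has zero mass and first moment, $N^2\asymp\int|\xi|^{-d-b}|\hat\eta|^2\asymp\|\eta\|^2_{H^{-(d+b)/2}}$ uniformly. By \eqref{EL}, $\int U\rd\rho'=\int U'\rd\rho=-\frac12\iint W\rd\eta\rd\eta$. That is,
\begin{equation}\label{diff}
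|\Sigma-\Sigma'|^2+\tfrac12(m-m')^2+2\int U\rd\rho'=-\eps\iint g\rd\eta\rd\eta\le C\eps N^2\,.
\end{equation}

Let $\bar\eta$ be a weak limit of $\eta/N$ in $H^{-(d+2)/2}$. By \eqref{gb}, the form with kernel $g^{\rm a}$ is compact with respect to this norm, so it passes to the limit. Since $\iint g\rd\eta\rd\eta\le0$, this gives $\bar\eta\neq0$ and
\begin{equation}\label{lsc}
\langle g_0*\bar\eta,\bar\eta\rangle\le\lim N^{-2}\iint g\rd\eta\rd\eta\le0\,.
\end{equation}

As $U'$ is nonnegative and bounded in $C^{1,1}$, we have $|\nabla U'|^2\le CU'$ on $\supp\rho$. So \eqref{diff} gives $\int|\nabla U'|\rd\rho\le C\sqrt\eps N$. Let $\phi$ be smooth and supported near the sphere. Since $\partial_tU'=0$ on $\supp\rho'$, Proposition \ref{prop_lim}(ii) gives
\[
\langle\eta,\phi\,\partial_tQ\rangle=\int\phi\,\partial_tU'\rd\rho-\eps\langle\eta,\phi\,\partial_tV'\rangle=o(N)\,.
\]
Hence $(t-R)\bar\eta=0$, and $\bar\eta$ is a single layer on the sphere with density in $H^{-s}(S)$. Its components of degree at most two vanish by centering and \eqref{diff}. Also $\bar\eta_3\perp T$, and the left side of \eqref{lsc} is $\cJ(\bar\eta)$.

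It remains to check \eqref{test}. We have $Q=(\partial_tQ)^2/(4t^2)$. On $\supp\rho$, $\partial_tQ=-\eps\partial_tV$ and $\eps\partial_t(V-V')=-\partial_tU'$. On $\supp\rho'$, $\partial_tQ=-\eps\partial_tV'$. With $\tilde\phi=\phi/(4t^2)$ this gives
\[
\eps^{-1}\langle\eta,\phi Q\rangle=\eps\langle\eta,\tilde\phi(\partial_tV')^2\rangle-\int\tilde\phi\,\partial_t(V+V')\,\partial_tU'\rd\rho=o(N)\,,
\]
because $H^{(d+b)/2}$ is an algebra. Since $\langle\eta,\phi U\rangle=-\int\phi U\rd\rho'$, it follows from \eqref{diff} that
\[
|\langle\eta,\phi V\rangle|\le-\tfrac12\|\phi\|_\infty\iint g\rd\eta\rd\eta+o(N)\,.
\]
Divide by $N$. By Proposition \ref{prop_lim}(ii), $V$ converges strongly in $H^{(d+2)/2}$. Let $N_0=\lim N$, so that $N_0\bar\eta=\nu-\nu'$. Then \eqref{lsc} gives
\[
|\langle\bar\eta,\phi u\rangle|\le-\|\phi\|_\infty N_0\,\cJ(\bar\eta)\le\delta\|\phi\|_\infty N_0\|\bar\eta_3\|^2\,.
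\]
This is \eqref{test}, and Lemma \ref{lem_rigid} contradicts $\bar\eta\neq0$.
\end{proof}

\section{The case $d=5$}\label{sec_5}

Write $P_*=-\cos3\theta$ on $S^4$, where $\theta\in[0,\frac\pi3]$ is the distance to $M$. Then $(t,\theta)$ are polar coordinates on a sector in the plane of diagonal matrices, and this sector is a fundamental domain for $\cG$. For $0<\theta<\frac\pi3$ the orbits are connected three-dimensional manifolds. On invariant functions, $\Delta_S=\partial_\theta^2+3\cot(3\theta)\partial_\theta$.

\begin{lemma}\label{lem_edge}
Let $\tau$ be close to $\tau_*$, and let $(\nu,u)$ be a $\cG$-invariant aligned limit pair. There is $\theta_*\in(0,\frac\pi3)$ such that:

(i) For $\theta>\theta_*$, $u=0$ and $\nu$ has a positive density. There is no atom at $\theta_*$.

(ii) Both $\supp\nu$ and $\{u>0\}$ accumulate at $\theta_*$ from the left.

(iii) $u^{(6)}(\theta)$ has a positive limit as $\theta\to\theta_*$ outside $\supp\nu$.
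\end{lemma}

\begin{proof}
With $y=\ell(\ell+3)$, formula \eqref{J} reads
\[
\lambda_\ell=c_*\frac{y-y_*}{q(y)},\qquad q(y)=(y-10)(y-4)y(y+2),\qquad y_*=10+5\tau\,.
\]
Since $q$ vanishes for $\ell\le2$, we have $q(-\Delta_S)u=c_*(-\Delta_S-y_*)(\nu-1)$. Divide $q(y)=(y-y_*)\tilde q(y)+q(y_*)$, and put $\cL=\tilde q(-\Delta_S)=-\partial_\theta^6+\cdots$. Defining $f$ by the first equation below, we get
\begin{equation}\label{loc}
\cL u=c_*\nu-f,\qquad(-\Delta_S-y_*)(f-c_*)=q(y_*)u\,.
\end{equation}
As $\tau\downarrow\tau_*$, \eqref{ub} gives $u\to0$ in $H^3\subset C^{1/2}$. So $f\to c_*(1-\cos3\theta)$ as distributions, and then in $C^2(S)$ by elliptic regularity. Since $f'$ vanishes at both ends of $[0,\frac\pi3]$, $f$ is strictly increasing for $\tau$ close to $\tau_*$.

By the Frobenius method, $\cL\phi=0$ has even analytic solutions $\phi_i=\theta^{2i}(1+O(\theta^2))$ and solutions $\psi_i=\phi_i\ln\theta+O(\theta^6)$, for $i=0,1,2$. Fix $\theta_1>0$, independent of $\tau$, so small that the following hold on $(0,\theta_1]$: the $\phi_i$ are positive, $\phi_2/\phi_1$ is increasing, and the successive Wronskians of $\phi_0,\psi_0,\phi_1,\psi_1,\phi_2,\psi_2$ do not vanish. Then $\cL$ is a product of first order operators there, and Rolle's theorem applies to it \cite{Pol}.

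As $\tau\downarrow\tau_*$, the distribution functions of $\nu$ converge uniformly on $I=(\theta_1/2,\theta_1)$. So \eqref{loc} gives $u\to0$ in $W^{5,\infty}(I)$, and $u^{(6)}\ge c>0$ on $I\setminus\supp\nu$. By Lemma \ref{lem_1d}(ii) with $m=0$, $u$ vanishes on a subinterval of $I$. Let $\tilde u$ be the part of $u$ to the right of it. Then
\[
0=c_*\int\tilde u\rd\nu=\langle\cL\tilde u,\tilde u\rangle+\int f\tilde u\rd\sigma\ge\int\tilde u(f-C\tilde u)\rd\sigma\,,
\]
and hence $\tilde u=0$.

Let $\theta_*<\theta_1$ be minimal with $u=0$ on $[\theta_*,\frac\pi3]$. It is positive because $u_3\ne0$. For $\theta>\theta_*$ we have $c_*\nu=f\sigma$, so $f>0$ there. By \eqref{loc}, $u\in C^4$ and $u^{(5)}$ has bounded variation near $\theta_*$. An atom at $\theta_*$ would give $u^{(5)}(\theta_*-)>0$, so that $u<0$ just to the left. This proves (i), and shows that $u,\dots,u^{(5)}$ tend to $0$ at $\theta_*$.

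Testing \eqref{loc} with $\phi_i$ gives
\begin{equation}\label{mom}
c_*\int_{\theta<\theta_*}\phi_i\rd\nu=\int_{\theta<\theta_*}\phi_if\rd\sigma,\qquad i=0,1,2\,.
\end{equation}
The case $i=0$ and the monotonicity of $f$ give $f(\theta_*)>0$, and (iii) follows.

For (ii), suppose that $\nu$ has no mass in a maximal interval $(\theta',\theta_*)$. If $\theta'>0$, then $u$ has a double zero at $\theta'$ and a sixfold zero at $\theta_*$. By Rolle's theorem, $f=-\cL u$ has two zeros in between. If $\theta'=0$, the left side of \eqref{mom} vanishes for $i=1,2$, so $f$ changes sign twice. Both cases contradict the monotonicity of $f$. The statement on $\{u>0\}$ holds by minimality of $\theta_*$.
\end{proof}

\begin{theorem}\label{thm_5}
Let $d=5$. After decreasing $\tau_5$, the aligned minimizer in Theorem \ref{thm_sym} has the following form. Its support is $\{h(\theta)\omega:\omega\in S^4,\ \theta=\theta(\omega)\in Z\}$, with $h$ Lipschitz and $Z\subset[0,\frac\pi3]$ closed. The set $Z$ contains a nondegenerate interval $[\theta_\infty,\theta_+]$ with $\theta_\infty>0$, and a sequence of isolated points increasing to $\theta_\infty$.
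\end{theorem}

\begin{proof}
It suffices to argue along a sequence as in Proposition \ref{prop_lim}. Let $(\nu,u)$ be the limit, and let $\nu^\eps$ be the distribution of $\theta$ under $\rho$, with support $Z$. The main point is to find $c>0$ and a fixed interval $I\ni\theta_*$ such that
\begin{equation}\label{six}
(u^\eps)^{(6)}\ge c\quad\text{on }I\setminus Z\,.
\end{equation}

\emph{Step 1: the kernel on the sector.} Let $x,y$ be points of the sector near $(R,\theta_*)$. They are diagonal matrices with distinct eigenvalues in the same order. So $|x-\gamma y|^2$, as a function on the orbit of $y$, has a unique and nondegenerate minimum at $\gamma y=y$. By the Morse lemma with parameters, it equals $|x-y|^2+|\zeta|^2$ in local coordinates $\zeta\in\R^3$.

Hence the average of $g(x-\gamma y)$ over $\cG$ is, up to a smooth term, $\int g(x-y,\zeta)\mathcal A(x,y,\zeta)\rd\zeta$. Here $\mathcal A$ is smooth, compactly supported, and positive at $\zeta=0$, and we may take it even in $\zeta$. By \eqref{gb}, the contributions of $g^{\rm a}$ and of the $O(|\zeta|^2)$ part of $\mathcal A$ have $x$-derivatives up to order six dominated by $|\zeta|^{-5/2}$. They are therefore bounded. For $z\in\R^2\setminus\{0\}$,
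\[
\int_{\R^3}\nabla_z^6g^{\rm r}(z,\zeta)\rd\zeta=-\frac{\pi^{3/2}\,\Gamma(-\frac{b+3}2)}{\eps b\,\Gamma(-\frac b2)}\,\nabla^6|z|^{5-\eps}\,,
\]
and the fraction tends to $2\pi^2/15$. So the averaged kernel is
\begin{equation}\label{ker}
-A(x,y)|x-y|^{5-\eps}+k_1(x,y)\,,
\end{equation}
where $A\ge c>0$ is smooth and $k_1$ has six bounded $x$-derivatives, uniformly for small $\eps\ge0$.

Let $\chi(\theta)$ be a cutoff, equal to $1$ near $\theta_*$ and supported in a small interval $I_1$. Split $V=V^{\rm near}+V^{\rm far}$ with $V^{\rm near}=g*(\chi\rho)$. On a fixed neighborhood of $(R,\theta_*)$, $V^{\rm far}$ converges smoothly to a limit $V_0^{\rm far}$, and $V$ is bounded in $C^{4,1/2}$. Therefore $\|h-R\|_{C^3}=O(\eps)$ there. Since $(u^\eps)'=V_\theta(h(\theta),\theta)$, we also have $u^\eps\to u$ in $C^4$. At $\theta\notin Z$, put $n=1+\int|\theta-\theta'|^{-\eps}\chi\rd\nu^\eps(\theta')$. Then
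\[
|\nabla^5V|\le Cn,\qquad|h^{(4)}|\le C\eps n,\qquad|(u^\eps)^{(5)}|\le Cn\,.
\]
In particular $(u^\eps,Z)$ is admissible near $\theta_*$.

\emph{Step 2: the sixth derivative.} Fix $\theta\notin Z$. Let $X(\xi)$ be the point with polar coordinates $(h(\theta)+h'(\theta)\xi,\theta+\xi)$, and let $\tilde U(\xi,\upsilon)$ be the value of $U$ at radial distance $\upsilon$ from $X(\xi)$. The graph of $h$ becomes $\upsilon=\tilde h(\xi)$, with $\tilde h(0)=\tilde h'(0)=0$. Since $\partial_tU=0$ on it,
\[
\tilde U_{\xi\upsilon}(0,0)=0,\qquad\eps(u^\eps)'(\theta+\xi)=\tilde U_\xi(\xi,\tilde h(\xi))\,.
\]
Differentiate the last identity five times at $\xi=0$. The term containing $\tilde h^{(5)}$ has coefficient zero. Every other term except $\partial_\xi^6\tilde U$ is a product of derivatives $\tilde h'',\tilde h''',\tilde h^{(4)}$ with a derivative of $\tilde U_\xi$ of order at most four. No such term contains both $\tilde h^{(4)}$ and a fifth derivative of $\tilde U$, so each is $O(\eps^2n)$. As $Q$ is a quartic in $t$,
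\[
(u^\eps)^{(6)}(\theta)=\partial_\xi^6\big[V(X(\xi))\big]_{\xi=0}+O(\eps n)\,.
\]

Consider a source point $y$ on the graph, at angle $\theta+\xi'$. It differs from $X(\xi')$ by $O(\xi'^2)$. Replacing it by $X(\xi')$ changes the sixth derivative of the first term in \eqref{ker} by $O(|\xi'|^{-\eps})$. That term then becomes $-\tilde A(\xi,\xi')|\xi-\xi'|^{5-\eps}$, with $\tilde A\ge c$ uniformly smooth. Its sixth derivative at $\xi=0$ is
\[
\eps(1-\eps)(2-\eps)\cdots(5-\eps)\,\tilde A\,|\xi'|^{-1-\eps}+O(|\xi'|^{-\eps})\,.
\]
Now $c\eps|\xi'|^{-1-\eps}-C|\xi'|^{-\eps}\ge-2C$ for small $\eps$, because the left side is negative only when $|\xi'|>c\eps/C$. The error $O(\eps n)$ is absorbed in the same way. We obtain
\[
(u^\eps)^{(6)}\ge\partial_\theta^6V_0^{\rm far}-C\nu^\eps(I_1)-o(1)\qquad\text{off }Z\,,
\]
with $C$ independent of $I_1$.

For $\eps=0$, \eqref{ker} gives $|u^{(6)}-\partial_\theta^6V_0^{\rm far}|\le C\nu(I_1)$ off $\supp\nu$. By Lemma \ref{lem_edge}(i), $\nu(\bar I_1)$ is as small as we like. Lemma \ref{lem_edge}(iii) and the continuity of $\partial_\theta^6V_0^{\rm far}$ now give \eqref{six}.

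\emph{Step 3: conclusion.} By Lemma \ref{lem_edge}(i) and Lemma \ref{lem_1d}(ii), $Z$ contains an interval in $I$ to the right of $\theta_*$. Extend it maximally to the left, up to $\theta_\infty$. By Lemma \ref{lem_edge}(ii), for small $\eps$ there are points $\theta'<\theta''<\theta_*$ in $I$ with $\theta'\in Z$ and $u^\eps(\theta'')>0$. Hence $\theta_\infty>\theta''$. By Lemma \ref{lem_1d}(i), all points of $Z\cap I$ to the left of $\theta_\infty$ are isolated.

If there were finitely many of them between $\theta'$ and $\theta_\infty$, some gap in $I$ would end at $\theta_\infty$. The function $u^\eps\in C^4$ has a double zero at the left end of that gap and a fivefold zero at $\theta_\infty$. By Rolle's theorem, $(u^\eps)^{(4)}$ would vanish twice inside the gap, and also at $\theta_\infty$. This is impossible, since it is strictly convex there by \eqref{six}.
\end{proof}

\begin{thebibliography}{BUKB}
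\bibitem[BCLR]{BCLR} D.~Balagu\'e, J.~A.~Carrillo, T.~Laurent, G.~Raoul. Dimensionality of local minimizers of the interaction energy. \emph{Arch. Ration. Mech. Anal.} 209 (2013).
\bibitem[BUKB]{BUKB} J.~von Brecht, D.~Uminsky, T.~Kolokolnikov, A.~Bertozzi. Predicting pattern formation in particle interactions. \emph{Math. Models Methods Appl. Sci.} 22 (2012).
\bibitem[Car]{Car} \'E.~Cartan. Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques. \emph{Math. Z.} 45 (1939).
\bibitem[CCP]{CCP} J.~A.~Ca\~nizo, J.~A.~Carrillo, F.~S.~Patacchini. Existence of compactly supported global minimisers for the interaction energy. \emph{Arch. Ration. Mech. Anal.} 217 (2015).
\bibitem[CFP]{CFP} J.~A.~Carrillo, A.~Figalli, F.~S.~Patacchini. Geometry of minimizers for the interaction energy with mildly repulsive potentials. \emph{Ann. Inst. H. Poincar\'e C} 34 (2017).
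\bibitem[CH]{CH} J.~A.~Carrillo, Y.~Huang. Explicit equilibrium solutions for the aggregation equation with power-law potentials. \emph{Kinet. Relat. Models} 10 (2017).
\bibitem[CR]{CR} T.~E.~Cecil, P.~J.~Ryan. \emph{Geometry of Hypersurfaces}. Springer, 2015.
\bibitem[CS]{CS} J.~A.~Carrillo, R.~Shu. From radial symmetry to fractal behavior of aggregation equilibria for repulsive-attractive potentials. \emph{Calc. Var. Partial Differential Equations} 62 (2023).
\bibitem[CV]{CV} L.~Caffarelli, J.~L.~V\'azquez. Asymptotic behaviour of a porous medium equation with fractional diffusion. \emph{Discrete Contin. Dyn. Syst.} 29 (2011).
\bibitem[DLM1]{DLM1} C.~Davies, T.~Lim, R.~J.~McCann. Classifying minimum energy states for interacting particles: spherical shells. \emph{SIAM J. Appl. Math.} 82 (2022).
\bibitem[DLM2]{DLM2} C.~Davies, T.~Lim, R.~J.~McCann. Classifying minimum energy states for interacting particles: regular simplices. \emph{Comm. Math. Phys.} 399 (2023).
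\bibitem[FM]{FM} R.~L.~Frank, R.~W.~Matzke. Minimizers for an aggregation model with attractive-repulsive interaction. arXiv:2307.13769.
\bibitem[Kel]{Kel} O.~D.~Kellogg. On bounded polynomials in several variables. \emph{Math. Z.} 27 (1928).
\bibitem[Lop]{Lop} O.~Lopes. Uniqueness and radial symmetry of minimizers for a nonlocal variational problem. \emph{Commun. Pure Appl. Anal.} 18 (2019).
\bibitem[P\'ol]{Pol} G.~P\'olya. On the mean-value theorem corresponding to a given linear homogeneous differential equation. \emph{Trans. Amer. Math. Soc.} 24 (1922).
\bibitem[Rob]{Rob} H.~Robbins. Junction phenomena for optimal control with state-variable inequality constraints of third order. \emph{J. Optim. Theory Appl.} 31 (1980).
\bibitem[Shu1]{Shu1} R.~Shu. A family of explicit minimizers for interaction energies. arXiv:2501.14666.
\bibitem[Shu2]{Shu2} R.~Shu. Extended convexity and uniqueness of minimizers for interaction energies. arXiv:2503.09948.
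\bibitem[Shu3]{Shu3} R.~Shu. Break of radial symmetry for a class of attractive-repulsive interaction energy minimizers. arXiv:2412.20248.
\bibitem[Tka]{Tka} V.~G.~Tkachev. Hsiang cubics as spherical Chebyshev polynomials: equioscillation and idempotent quadrature. arXiv:2610.13532.
\end{thebibliography}

\end{document}
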